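\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\PP}{\mathbb{P}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\title{\Large\textbf{The golden chain and the polynomial solutions of the
quantum Knizhnik-Zamolodchikov equations}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Temperley-Lieb chain is shown to have a second combinatorial point, at which
the loop weight is the golden ratio. At this point, the polynomial solutions of
the quantum Knizhnik-Zamolodchikov equations are the reduced density matrices of
the infinite and half-infinite golden chain of Fibonacci anyons, for segments of
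any length. They also give all local probabilities of the critical
random-cluster model with $Q=(3+\sqrt5)/2$ on the square lattice. An explicit
formula for the two-point function at every distance follows. For all loop
weights between $1$ and $2$, the homogeneous limit of the boundary solution is
shown to have asymptotically the same local correlations as the ground state.
This includes the Heisenberg antiferromagnet.
\end{abstract}

\section{Introduction}

The Temperley-Lieb chain is the one-dimensional quantum system with Hamiltonian
\begin{equation}
 \label{eq:H}
 H=-\sum_i e_i,\qquad e_i^2=\tau e_i,\quad e_ie_{i\pm1}e_i=e_i,\quad
 e_ie_j=e_je_i\ \ (|i-j|>1).
\end{equation}
Its two-dimensional counterpart is the critical random-cluster model with cluster
weight $Q=\tau^2$. The value $\tau=2$ gives the Heisenberg antiferromagnet. The
value $\tau=1$ gives bond percolation and the XXZ chain at $\Delta=-\frac12$. For
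$\tau=(1+\sqrt5)/2$, one obtains the \emph{golden chain} of Fibonacci anyons
\cite{golden}. It is the Hamiltonian limit of the hard-square model at its
tricritical point, that is, of the critical model of Andrews, Baxter and
Forrester with $r=5$ \cite{ABF}.

The value $\tau=1$ is known as the combinatorial point \cite{RS,ZJ}. There, the
finite-size ground states are specialisations of polynomial solutions of the
quantum Knizhnik-Zamolodchikov (qKZ) equations. This holds for periodic chains
\cite{Pasquier,DFZJ}, for reflecting boundaries \cite{DF,DFZJb} and, as Hagendorf
and Li\'enardy showed, for a family of boundary magnetic fields \cite{HL}. It has
led to many exact formulas for correlations and overlaps, see for example
\cite{ZJ,HP}. The polynomials exist for every $\tau$. For $\tau\neq1$, however,
their equations shift the spectral parameters, and they are no longer
eigenvectors. They have then served mainly as generating functions for plane
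partitions and alternating sign matrices.

Away from the combinatorial and free-fermion points, correlation functions are
much less explicit. For the models of \cite{ABF}, the vertex-operator method
gives multiple integrals \cite{FJMMN,LP}. At criticality, density matrices of
short segments have been computed from discrete functional equations
\cite{FW,WGKF}.

In this article, we prove that the polynomial solutions describe the golden chain
exactly. They give its density matrices in infinite volume, rather than its
eigenvectors in finite volume. This has several consequences. First, every local
probability of the random-cluster model with $Q=(3+\sqrt5)/2$ is a finite sum of
values of these polynomials. Second, the two-point function has a closed
expression at every distance, comparable to the one found at the combinatorial
point in \cite{KMST}. Third, the boundary solution gives the correlations near
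the end of a half-infinite chain. Our method also shows what the polynomials mean
for the other values $1<\tau\leqslant2$: they are ground states in an asymptotic
sense.

The mechanism is as follows. Write $\tau=2\cos\gamma$. Jimbo, Miwa and
collaborators found that infinite-volume correlation functions obey qKZ equations
in which a full turn shifts a spectral parameter by $2\gamma$
\cite{JMN,FJMMN,JKKMW}. For the polynomial solutions, the shift is $\pi-3\gamma$.
It vanishes for $\gamma=\pi/3$, and it equals $2\gamma$ for $\gamma=\pi/5$. This
coincidence does not suffice, because the equations have many solutions. We show
that the polynomials define a consistent family of \emph{positive} boundary
conditions. The uniqueness of the critical random-cluster measure \cite{DST,DLM}
then identifies them. No Bethe ansatz or analyticity assumption is needed.

We state our results in Section~\ref{sec:results}. Section~\ref{sec:poly}
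contains the properties of the polynomials that we need, in particular their
positivity. We apply them to the loop model in Section~\ref{sec:loop} and to the
quantum chains in Section~\ref{sec:chain}. The two-point function is computed in
Section~\ref{sec:two}. Section~\ref{sec:conclusion} discusses open problems.

\section{The golden point}
\label{sec:results}

We define the polynomials and the loop model in Section~\ref{sec:notations}, and
state five theorems in Section~\ref{sec:main}.

\subsection{Notations}
\label{sec:notations}

We take $0\leqslant\gamma\leqslant\pi/3$ and write
\begin{equation}
 [x]=\frac{\sin\gamma x}{\sin\gamma},\qquad \tau=[2],\qquad \ell=\pi/\gamma,
\end{equation}
so that $[\ell-x]=[x]$. For $\gamma=0$, we set $[x]=x$. The \emph{golden point}
is $\ell=5$, where $\tau=[3]=(1+\sqrt5)/2$. A trigonometric polynomial of degree
$D$ in $u$ is a linear combination of $\ee^{\ii\gamma ku}$ with
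$k=-D,-D+2,\dots,D$. In a list of arguments, $u^k$ stands for $k$ copies of $u$.

\subsubsection*{The polynomial solutions}

A link pattern is a non-crossing pairing of the points $1,\dots,N=2n$. The nested
pattern $\alpha_0$ pairs $i$ with $N+1-i$. On linear combinations of link
patterns, $\cup_i$ inserts an arc at the positions $i,i+1$, and $\cap_i$ joins
these two points and removes them. Closed loops are replaced by $\tau$, and
$e_i=\cup_i\cap_i$. A vector $\Psi(u)=\sum_\alpha\Psi_\alpha(u_1,\dots,u_N)\alpha$
obeys the \emph{exchange relations} if
\begin{equation}
 \label{eq:exchange}
 \check R_i(u_{i+1}-u_i)\Psi(u)=\Psi(s_iu),\qquad
 \check R_i(x)=\frac{[1-x]+[x]e_i}{[1+x]},
\end{equation}
for $1\leqslant i<N$, where $s_i$ exchanges $u_i$ and $u_{i+1}$. Put
$x=u_{i+1}-u_i$. According as $\alpha$ does not or does contain the arc
$(i,i+1)$, the component $\alpha$ of \eqref{eq:exchange} reads
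\begin{align}
 \label{eq:noarc}
 [1-x]\Psi_\alpha(u)&=[1+x]\Psi_\alpha(s_iu),\\
 \label{eq:arc}
 \sum_{\alpha'\neq\alpha,\ e_i\alpha'=\alpha}\Psi_{\alpha'}(u)
 &=\frac{[1+x]}{[x]}\bigl(\Psi_\alpha(s_iu)-\Psi_\alpha(u)\bigr).
\end{align}
The equations \eqref{eq:arc} contain a unitriangular system that determines all
components from $\Psi_{\alpha_0}$ \cite{ZJ}.

We use two known solutions. The \emph{cyclic solution} $\Psi$
\cite{Pasquier,DFZJ,ZJ} is a trigonometric polynomial of degree $n-1$ in each
variable. The \emph{reflecting solution} $\Phi$ \cite{DF,DFZJb} has degree $2n-2$.
They are fixed by
\begin{align}
 \label{eq:base}
 \Psi_{\alpha_0}&=\prod_{1\leqslant i<j\leqslant n}[1+u_j-u_i]
 \prod_{n<i<j\leqslant N}[1+u_j-u_i],\\
 \label{eq:baser}
 \Phi_{\alpha_0}&=\Psi_{\alpha_0}\prod_{1\leqslant i<j\leqslant n}[1+u_i+u_j]
 \prod_{n<i<j\leqslant N}[2+u_i+u_j].
\end{align}
The vector $\Psi$ depends only on differences of its arguments. The cited works
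establish that
\begin{gather}
 \label{eq:cyclic}
 \Psi_\alpha(u_1,\dots,u_N)=\Psi_{\alpha^\circ}(u_2,\dots,u_N,u_1+\ell-3),\\
 \label{eq:reflect}
 \Phi(u_1,\dots,u_N)=\Phi(-u_1,u_2,\dots,u_N)=\Phi(u_1,\dots,u_{N-1},\ell-3-u_N),
\end{gather}
where $\alpha^\circ$ is $\alpha$ with each point $i$ renamed $i-1$ modulo $N$.
(The variables of \cite[Section 3]{FZJ} are $z_j=\ee^{2\ii\gamma u_j}$ and
$q=-\ee^{-\ii\gamma}$.) Written in the spin basis, $\Phi$ is the limit
$\beta\to\infty$ of the solution of \cite{HL}, up to a change of gauge.

\subsubsection*{The loop model}

Each unit square of $\mathbb Z^2$ is a tile with two arcs, which join the
midpoints of its edges. In state A, they join bottom to left and top to right. In
state B, they join bottom to right and top to left. Fix $0<v<1$. Let $\Lambda$ be
a rectangle with $a$ columns and $b$ rows. We number its $2(a+b)$ boundary edges
anticlockwise, starting at the lower left corner. A tile configuration $\omega$
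in $\Lambda$ and a link pattern $\alpha$ drawn outside $\Lambda$ have the weight
\begin{equation}
 W(\alpha,\omega)=[1-v]^{\#\mathrm A}\,[v]^{\#\mathrm B}\,\tau^{\#\text{loops}}.
\end{equation}
For fixed $\alpha$, it defines a probability measure $\PP^\alpha_\Lambda$. This
is the loop form of the critical random-cluster model with $Q=\tau^2$, which is
isotropic for $v=\frac12$. As $\Lambda$ exhausts the plane, these measures have a
unique limit $\PP$ (see Lemma~\ref{lem:limit}).

We write $\omega_\Lambda$ for the tiles in $\Lambda$. The \emph{exterior pattern}
$\Pi_\Lambda$ records how the boundary edges of $\Lambda$ are connected outside
$\Lambda$. We allow $a=0$ or $b=0$, in which case $\Lambda$ is a slit with two
sides.

\subsection{Main results}
\label{sec:main}

\subsubsection*{Local probabilities}

\begin{theorem}[Local probabilities]
\label{thm:plane}
At the golden point, for every rectangle $\Lambda$ with $a$ columns and $b$ rows,
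\begin{equation}
 \label{eq:main}
 \PP(\Pi_\Lambda=\alpha,\ \omega_\Lambda=\omega)
 =\frac{\Psi_\alpha\bigl(0^a,v^b,1^a,(1+v)^b\bigr)\,W(\alpha,\omega)}
 {\tau^{a^2+b^2}\bigl([1+v][2-v][2+v]\bigr)^{ab}}.
\end{equation}
For $b=0$, these probabilities belong to $\mathbb Z[\tau]$. For $v=\frac12$, they
all belong to $\mathbb Q(\sqrt5)$.
\end{theorem}

The theorem replaces the infinite complement of any rectangle by an explicit
random boundary condition. It gives the probability of every local event. It also
gives that of every connection event between finitely many points, although such
events depend on infinitely many tiles.

\subsubsection*{The density matrices}

An orthonormal basis for the golden chain is given by the sequences
$x_i\in\{1,\tau\}$ in which no two neighbours equal $1$. We call them paths. The
operator $e_i$ changes only $x_i$, and its matrix element between $x_i$ and
$x_i'$ is $\delta_{x_{i-1},x_{i+1}}\sqrt{x_ix_i'}/x_{i-1}$. We write
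$\langle\,\cdot\,\rangle$ for the ground-state expectation of the periodic chain,
in the limit of large even length.

A link pattern $\alpha$ on $2m$ points is also a Temperley-Lieb diagram $D_\alpha$
on $m$ strands, in which the points $i$ and $2m+1-i$ face each other. Thus
$D_\alpha$ is a word in $e_1,\dots,e_{m-1}$, and it acts on paths
$x=(x_0,\dots,x_m)$. We define
\begin{equation}
 \rho_m=\sum_\alpha\Psi_\alpha(0^m,1^m)D_\alpha,\qquad
 \rho_m^+=\sum_\alpha\Phi_\alpha(0^m,1^m)D_\alpha.
\end{equation}

\begin{theorem}[Density matrices]
\label{thm:chain}
For all $m\geqslant1$ and all paths $x,x'$ with $x_0=x_0'$ and $x_m=x_m'$,
\begin{equation}
 \bigl\langle\,|x'\rangle\langle x|\,\bigr\rangle
 =\frac{x_0x_m}{(1+\tau^2)\,\tau^{m^2}}\,\langle x'|\rho_m|x\rangle.
\end{equation}
\end{theorem}

Every local observable of the chain is a linear combination of such operators
$|x'\rangle\langle x|$. The first cases are
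\begin{equation}
 \rho_1=1,\qquad \rho_2=1+\tau^2e_1,\qquad
 \rho_3=1+(4\tau+3)(e_1+e_2)+\tau^4(e_1e_2+e_2e_1).
\end{equation}
The second gives $\langle e_i\rangle=\sqrt5-1$, which is the Bethe-ansatz value.

\subsubsection*{The two-point function}

Let $K_m$ be the number of loops that separate the vertices $(0,0)$ and $(m,0)$.
We consider the generating function
\begin{equation}
 G_m(w)=\tau^{m^2}\,\mathbb E\bigl[(w/\tau)^{K_m}\bigr].
\end{equation}
For $m=2r$, the quantity $\tau^{-m^2}G_m(0)$ is the probability that two vertices
of the random-cluster model, $r$ diagonal steps apart, are connected. For the
golden chain, put $\sigma_i=\tau$ if $x_i=1$ and $\sigma_i=-\tau^{-1}$ otherwise.
Then $\langle\sigma_i\rangle=0$ and $\langle\sigma_i^2\rangle=1$.

\begin{theorem}[Two-point function]
\label{thm:two}
At the golden point, we have
$G_m(\kappa+\kappa^{-1})=\sum_{k=0}^m\kappa^{m-2k}I_{m,k}$, where
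\begin{equation}
 \label{eq:I}
 I_{m,k}=\frac{(-\tau^2)^{k(m-k)}}{k!}\oint\prod_{i=1}^k
 \frac{\diff t_i}{2\pi\ii\,t_i^m}\,\frac{(1-t_i)^{2m}}{1-\tau t_i+t_i^2}
 \prod_{i\neq j}\frac{(t_i-t_j)(1-\tau t_j+t_it_j)}
 {(1-t_i-\tau^{-1}t_j+t_it_j)^2}
\end{equation}
and the contours are small circles around $0$. Moreover,
\begin{equation}
 \label{eq:gauss}
 \langle\sigma_0\sigma_m\rangle=\tau^{-m^2}G_m(-\tau^{-1}),\qquad
 \PP(K_m=m)=\tau^{-m(m-1)}.
\end{equation}
\end{theorem}

For example, we obtain
\begin{equation}
 G_2=w^2+\tau^3,\quad G_3=w^3+(20\tau+12)w,\quad
 G_4=w^4+(180\tau+111)w^2+513\tau+317.
\end{equation}
Hence, opposite corners of a face are connected with probability $1/\tau$. The
second formula in \eqref{eq:gauss} is a Gaussian law of the kind predicted
asymptotically for emptiness formation probabilities \cite{KLNS}. Here, it is
exact for every $m$.

\subsubsection*{The boundary}

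Next, we take $v=\frac12$ and keep only the tiles to the right of the vertical
axis, which we call the wall. On the wall, an arc joins the left edges of the rows
$2j-1$ and $2j$ for each $j$. This corresponds to free boundary conditions for the
random-cluster model. A \emph{wall rectangle} has $a$ columns, consists of $b$ of
these pairs of rows, and touches the wall. Its link patterns involve only its
three other sides, and $W$ counts the loops closed with the wall arcs. We denote
the infinite-volume measure by $\PP^+$.

The open golden chain has $x_0=x_L=1$, with even $L$, and the sum in \eqref{eq:H}
runs over $1\leqslant i<L$. We write $\langle\,\cdot\,\rangle^+$ for its
ground-state expectation as $L\to\infty$.

\begin{theorem}[Boundary]
\label{thm:boundary}
At the golden point, for every wall rectangle $\Lambda$,
\begin{equation}
 \label{eq:mainr}
 \PP^+(\Pi_\Lambda=\alpha,\ \omega_\Lambda=\omega)
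 =\frac{\Phi_\alpha\bigl(0^a,(\frac12)^{2b},1^a\bigr)\,W(\alpha,\omega)}
 {\tau^{2a^2-a+2b^2-b}\bigl([\frac32]^2[\frac52]\bigr)^{2ab}}.
\end{equation}
For all paths with $x_0=x_0'=1$ and $x_m=x_m'$, we have
\begin{equation}
 \label{eq:chainr}
 \bigl\langle\,|x'\rangle\langle x|\,\bigr\rangle^+
 =x_m\,\tau^{m-2m^2}\langle x'|\rho^+_m|x\rangle.
\end{equation}
\end{theorem}

For instance, $\rho_2^+=1+(4\tau+3)e_1$. Therefore, the first two anyons of the
chain fuse to the vacuum with probability $1-\tau^{-5}$.

\subsubsection*{Other loop weights}

Gluing two link patterns gives the bilinear form
$\langle\alpha'|\alpha\rangle=\tau^{\#\text{loops}}$. We write
$\langle X\rangle_\psi=\langle\psi|X\psi\rangle/\langle\psi|\psi\rangle$. Let
$g_L$ be the ground state of the open chain on the link patterns of $L$ points,
that is, the Perron-Frobenius vector of $-H$. Let $\phi_L=\Phi(0^L)$ be the
homogeneous limit of the reflecting solution.

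\begin{theorem}[Asymptotic ground states]
\label{thm:asymptotic}
Let $1\leqslant\tau\leqslant2$. Let $X$ be a word in $e_1,\dots,e_{m-1}$, and
$X_j$ the word obtained by adding $j\geqslant0$ to each index. Then
\begin{equation}
 \langle X_j\rangle_{\phi_L}-\langle X_j\rangle_{g_L}\to0
 \qquad\text{as }L-j\to\infty.
\end{equation}
\end{theorem}

For $\tau=1$, the two vectors are proportional. For $\tau=2$, the link patterns
are the valence-bond singlets, and the form is their usual scalar product. Thus,
all rotation-invariant local correlations of the Heisenberg antiferromagnet are
limits of those of the explicit integer vectors $\phi_L$.

\section{Properties of the polynomial solutions}
\label{sec:poly}

In this section, $\gamma>0$. Statements that do not involve $\ell$ extend to
$\gamma=0$ by continuity.

\subsection{Reduction and integrality}

The next two lemmas are standard, see for example \cite{ZJ,HP}. We include their
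short proofs to fix the normalisations.

\begin{lemma}
\label{lem:reduction}
Let $\hat u$ be the list of the $u_j$ with $j\neq i,i+1$, and
$f_i=\prod_{j<i}[2+t-u_j]\prod_{j>i+1}[1+u_j-t]$. With the displayed arguments at
the positions $i,i+1$, we have
\begin{equation}
 \label{eq:reduction}
 \Psi(\dots,t+1,t,\dots)=f_i\cup_i\Psi(\hat u),\qquad
 \cap_i\Psi(\dots,t,t+1,\dots)=\tau f_i\,\Psi(\hat u).
\end{equation}
The same holds for $\Phi$, with $f_i$ multiplied by
$\prod_{j\neq i,i+1}[2+t+u_j]$.
\end{lemma}

\begin{proof}
Since $\check R_i(1)=\tau^{-1}\cup_i\cap_i$, the two relations are equivalent,
and $\Psi(\dots,t+1,t,\dots)=f_i\cup_i\Xi_i$ for some vector $\Xi_i$. The identity
\begin{equation}
 \check R_i(t-u)\check R_{i-1}(t+1-u)\cup_i=\frac{[1+u-t]}{[2+t-u]}\cup_{i-1}
\end{equation}
shows that $\Xi_i$ does not depend on $i$. Taking $i=1$, we see that it obeys the
exchange relations in $\hat u$. Taking $i=n$, we see from \eqref{eq:base} that its
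nested component is that of $\Psi(\hat u)$. The two vectors are therefore equal.
The proof for $\Phi$ uses \eqref{eq:baser} instead.
\end{proof}

\begin{lemma}
\label{lem:integral}
Let $q=\ee^{\ii\gamma}$, and let $D$ be the degree of $\Psi$ or $\Phi$. Each
component, multiplied by $q^{D\sum_ju_j}$, is a polynomial in the variables
$t_j=(q^{2u_j}-1)/(q-q^{-1})$ with coefficients in $\mathbb Z[q,q^{-1}]$.
\end{lemma}

\begin{proof}
We have $q^{u_i+u_j}[1+u_j-u_i]=1+qt_j-q^{-1}t_i$ and
$q^{u_i+u_j}[k+u_i+u_j]=[k]+q^k\bigl(t_i+t_j+(q-q^{-1})t_it_j\bigr)$. This proves
the claim for $\alpha_0$. In \eqref{eq:arc}, we have
$[1+x]/[x]=(1+qt_{i+1}-q^{-1}t_i)/(t_{i+1}-t_i)$. Hence, the unitriangular system
preserves the claim.
\end{proof}

The components are real for real arguments. At the golden point, they therefore
lie in $\mathbb Z[\tau]$ if all $u_j$ are integers. They lie in
$\mathbb Q(\sqrt5)$ if all $2u_j$ and $\sum_ju_j$ are integers.

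\subsection{An auxiliary lattice model}

To control the signs of the components, we write them as partition functions. The
weights below are a loop version of the fermionic $q$-Hahn weights of
\cite{KMMO,ABW}. The construction is modelled on the planar networks for
Temperley-Lieb immanants \cite{RSk}, and the identity \eqref{eq:square} deforms
the urban renewal move for dimers \cite{Propp}. We prove everything that we use.

Consider parallel lines $1,2,\dots$, from left to right. Each has an occupation
number $0$ (empty), $1$ or $2$ (full), and carries a strand if and only if this
number is $1$. To the left of line $1$, there is a row of \emph{outputs}. A basis
state consists of the occupation numbers and of a link pattern on the outputs and
the strands.

The operator $F_d^{(k)}$ transfers $k$ units from line $d+1$ to line $d$, and is
zero if this is impossible. The operators $F_d^{(0)}$ and $F_d^{(2)}$ do not
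affect the link pattern. The operator $F_d=F_d^{(1)}$ acts as follows:
\begin{itemize}
\item for $(0,1)\to(1,0)$ and $(1,2)\to(2,1)$, the strand changes line;
\item for $(0,2)\to(1,1)$, an arc is created between the two lines;
\item for $(1,1)\to(2,0)$, the two strands are joined, and a closed loop gives
$\tau$.
\end{itemize}
The operator $K$ removes one unit from line $1$ and creates an output immediately
to the left of this line. For $1\to0$, the strand becomes the output. For
$2\to1$, an arc joins the output to line $1$. On an empty line, $K$ is zero.

We set $[x]_0=1$, $[x]_1=[x]$ and $[x]_2=[x][x-1]$. Then
\begin{equation}
 \label{eq:complement}
 [x]_{2-k}\,[\ell+1-x]_k=[x]_2,\qquad k=0,1,2.
\end{equation}
Let $h_k(\xi)=[\ell/2-\xi]_k$. Thus $h(\xi):=h_1(\xi)=\cos\gamma\xi/\sin\gamma$
and $h_2(\xi)=h(\xi)h(\xi+1)$. Let $V_d(\xi)$ multiply a state by
$h_{2-\nu}(\xi)$, where $\nu$ is the occupation of line $d$. We define
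\begin{equation}
 X_d(x)=\sum_{k=0}^2[x]_kF_d^{(k)},\qquad
 R_d(\xi,\eta)=V_d(\eta)X_d(\eta-\xi)V_d(\xi)^{-1}.
\end{equation}
We think of the lines as carrying labels. The operator $R_d(\xi,\eta)$ exchanges
the labels $\xi,\eta$ of the lines $d,d+1$, and $K$ lowers the label of line $1$
by one. If line $d$ is full or line $d+1$ is empty, then $R_d(\xi,\eta)$ acts as
the scalar $h_{2-\nu}(\eta)/h_{2-\nu}(\xi)$.

\begin{lemma}
\label{lem:YBE}
We have
$R_1(\eta,\zeta)R_2(\xi,\zeta)R_1(\xi,\eta)=R_2(\xi,\eta)R_1(\xi,\zeta)R_2(\eta,\zeta)$.
\end{lemma}

\begin{proof}
Consider a square whose edges carry parameters $x_1,\dots,x_4$ with sum $\ell+1$.
Vertex $i$ lies between the edges $i$ and $i+1$, and we put $y_i=x_i+x_{i+1}$,
with indices modulo $4$. For $n_i\in\{0,1,2\}$ with $n_1+n_3=n_2+n_4$, let
$S(x;n)$ be the sum of $\prod_i[x_i]_{k_i}$ over all $k_i\in\{0,1,2\}$ with
$k_i+k_{i+1}=n_i$. Each term is multiplied by the diagram formed by the edges with
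$k_i=1$, a closed loop counting as $\tau$. Let
$S=S(x;n)$ and $S'=S(x_3,x_4,x_1,x_2;2-n)$. We claim that
\begin{equation}
 \label{eq:square}
 C\,S=\prod_{i=1}^4[y_i]_{n_i}\;S',\qquad
 C=[y_1]_2[y_2]_2=[y_1][y_2][y_3][y_4].
\end{equation}
Ptolemy's identity for sines gives
\begin{equation}
 [x_1][x_3]+[x_2][x_4-1]=[y_1][y_2],\qquad [x_1][x_3]+[x_2-1][x_4]=[y_3][y_4].
\end{equation}
We multiply these two equations and use
\begin{equation}
 [x_1][x_3]-[x_1-1][x_3-1]=[x_2+x_4]=\tau[x_2][x_4]-[x_2][x_4-1]-[x_2-1][x_4].
\end{equation}
This gives $C=[x_1]_2[x_3]_2+\tau[x_1][x_2][x_3][x_4]+[x_2]_2[x_4]_2$, which is
$S(x;2222)$. Up to the symmetries of the square, there are seven cases:
\begin{equation*}
\begin{array}{c|c|c|c}
 n & S & S' & \prod_i[y_i]_{n_i}\\ \hline
 0000 & 1 & C & 1\\
 1100 & [x_2] & [x_2][y_3][y_4] & [y_1][y_2]\\
 2200 & [x_2]_2 & [x_2]_2 & C\\
 2101 & [x_1][x_2] & [x_1][x_2] & C\\
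 1111 & [x_1][x_3]D+[x_2][x_4]D' & [x_1][x_3]D+[x_2][x_4]D' & C\\
 1122 & [x_4][y_1][y_2] & [x_4] & C[y_1][y_2]\\
 2222 & C & 1 & C^2
\end{array}
\end{equation*}
Here, $D$ and $D'$ are the two pairings of the four vertices. In the other rows
the diagram is unique and has been omitted. Each row verifies \eqref{eq:square}.

Now consider the terms of the lemma in which $p$ units enter line $1$, $s$ units
leave line $3$, and the occupation of line $2$ changes from $\nu$ to
$\nu'=\nu+s-p$. The factors $V_1$ combine in the same way on both sides. We cancel
them, multiply by $h_2(\xi)$ and use \eqref{eq:complement}. With
\begin{equation}
 x=(\eta-\xi,\ \tfrac\ell2+1+\xi,\ \tfrac\ell2-\zeta,\ \zeta-\eta),\qquad
 n=(\nu,\ 2-s,\ 2-\nu',\ p),
\end{equation}
the two sides become
\begin{equation}
 [y_4]_{2-n_2}\,S\qquad\text{and}\qquad
 [y_4]_{n_4}\frac{[y_3]_{n_3}}{[y_3]_{2-n_1}}\,S'.
\end{equation}
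Indeed, on the left, a first transfer of $k$ units gives the multiplicities
$(k,\nu-k,2-\nu+k-s,p-k)$ to $x_1,\dots,x_4$. On the right, a first transfer of
$j$ units gives them the multiplicities $(s-j,\nu+j-p,2-\nu-j,j)$. In both cases,
the strands follow the edges of multiplicity one. The four vertices are attached
to the incoming line $2$, line $3$, the outgoing line $2$ and line $1$, in this
order. By \eqref{eq:complement}, the equality of the two sides is
\eqref{eq:square}.
\end{proof}

\begin{lemma}
\label{lem:RE}
Let $\check R$ act on the two outputs created by the two operators $K$. Then
\begin{equation}
 \check R(\eta-\xi)\,KR_1(\xi-1,\eta)K
 =R_1(\xi-1,\eta-1)\,KR_1(\eta-1,\xi)K\,R_1(\xi,\eta).
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $1$. Since $V(\xi-1)K=h(\xi-1)KV(\xi)$, the claim reduces to
\begin{equation}
 \label{eq:RE}
 \check R(x)\,KX(1+x)K=X(x)\,KX(1-x)K\,X(x).
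\end{equation}
We sort the terms by the number of units that leave line $2$, which is at most
two. The terms of order $0$ agree because $K^2$ joins the two outputs. Those of
order $1$ and $2$ agree because of
\begin{gather}
 eKFK=FK^2+K^2F,\qquad eKF^{(2)}K=FK^2F,\\
 FKFK+KFKF=2KF^{(2)}K+F^{(2)}K^2+K^2F^{(2)}.
\end{gather}
To check these relations, let $\nu$ be the initial occupation of line $1$. In the
first one, both sides vanish for $\nu=0$, and $eKFK$ is the diagram $K^2F$ for
$\nu=1$ and $FK^2$ for $\nu=2$. In the other two, line $2$ must be full. For
$\nu=0$, the only non-zero terms are $KFKF=K^2F^{(2)}$. For $\nu=2$, they are
$FKFK=F^{(2)}K^2$. For $\nu=1$, they are $FKFK=KFKF=KF^{(2)}K$ and
$eKF^{(2)}K=FK^2F$.
\end{proof}

\subsection{Positivity}

\begin{proposition}
\label{prop:positive}
We have $\Psi_\alpha(u)\geqslant0$ if
$u_1\leqslant\dots\leqslant u_N\leqslant u_1+\ell-2$. We have
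$\Phi_\alpha(u)\geqslant0$ if
$0\leqslant u_1\leqslant\dots\leqslant u_N\leqslant\ell/2-1$.
\end{proposition}

\begin{proof}
We call a product of integer powers of $h(u-1)$, $h(u)$ and $h(u+1)$ a
\emph{cosine monomial} in $u$.

\medskip\noindent\textit{Step 1: The partition function.}
In the cyclic case, we take $N$ lines with the labels $u_1,\dots,u_N$. Let $B(u)$
be the state in which the first $n$ lines are full and the others are empty.

In the reflecting case, we take $2N$ lines with the labels
$u_1,\bar u_1,\dots,u_N,\bar u_N$, where $\bar u=-u-1$. The lines
$1,3,\dots,2n-1$ are full and the others are empty. For $j=2,\dots,N$ in turn, we
move $u_j$ across $\bar u_{j-1},\dots,\bar u_1$ with the operators
$R(\bar u_i,u_j)$. Let $B(u)$ be the result. Its labels are
$u_1,\dots,u_N,\bar u_1,\dots,\bar u_N$. Since units only move to the left, its
last $N$ lines are empty.

In both cases, we define
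\begin{equation}
 Y(u)=T_N\cdots T_1B(u),\qquad
 T_i=R_{N-i}(u_i-1,u_N)\cdots R_1(u_i-1,u_{i+1})K.
\end{equation}
There are $N$ units and $N$ operators $K$. Hence, all lines end up empty, and
$Y(u)$ is a linear combination of link patterns on the $N$ outputs.

\medskip\noindent\textit{Step 2: The exchange relations.}
The operator $K$ commutes with $R_d$ for $d\geqslant2$. Thus $T_{i+1}T_i$ consists
of $KR_1K$, followed by operators that move the labels $u_{i+1}-1$ and $u_i-1$
together to the right. We apply $\check R_i(u_{i+1}-u_i)$ and use
Lemma~\ref{lem:RE}, which produces two extra operators $R_1$. By
Lemma~\ref{lem:YBE}, one of them can be moved to the end. There, it acts on empty
lines as $h_2(u_{i+1}-1)/h_2(u_i-1)$. The other can be moved through
$T_{i-1},\dots,T_1$, and then acts on $B(u)$ as $R_i(u_i,u_{i+1})$.

We claim that $R_i(u_i,u_{i+1})B(u)$ equals $B(s_iu)$, up to a factor
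$c(u_{i+1})/c(u_i)$ with a cosine monomial $c$. This is clear in the cyclic case.
In the reflecting case, we also apply $R_{N+i}(\bar u_i,\bar u_{i+1})$, which acts
as a scalar of this form. Lemma~\ref{lem:YBE} then reduces the claim to four
lines, with the labels $u,\bar u,u',\bar u'$. We have to compare
\begin{equation}
 R_1(u,u')R_3(\bar u,\bar u')R_2(\bar u,u')\qquad\text{with}\qquad R_2(\bar u',u).
\end{equation}
On the states $(2,0,0,0)$ and $(0,0,0,0)$, all these operators are scalars, and
the claim follows from $h_2(\bar u)=h_2(u)$. On $(2,0,2,0)$, the coefficients of
$(2,k,2-k,0)$ are
\begin{equation}
 [u+u'+1]_k\,\frac{h_{2-k}(u')\,h_k(\bar u')}{h_2(u)\,h_k(\bar u)}
 \qquad\text{and}\qquad
 [u+u'+1]_k\,\frac{h_{2-k}(u)}{h_2(u')}.
\end{equation}
Since $h$ is even, we have $h_{2-k}(u)h_k(\bar u)=h_2(u)$ for each $k$. The ratio
is therefore $h_2(u')^2/h_2(u)^2$, which proves the claim.

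We conclude that
$\check R_i(u_{i+1}-u_i)Y(u)=c_i(u_{i+1})c_i(u_i)^{-1}Y(s_iu)$ with cosine
monomials $c_i$. Choose a cosine monomial $\theta_N$ and put
$\theta_i=c_i\theta_{i+1}$. Then $\tilde Y=Y\prod_j\theta_j(u_j)$ obeys the
exchange relations.

\medskip\noindent\textit{Step 3: The degree.}
Let $D=n-1$ in the cyclic case and $D=2n-2$ in the reflecting case. The $M$
operators $R$ that involve $u_N$ can be applied after all the others, just before
the last $K$. At that stage, one unit is left, on a line $d\leqslant D+1$, and it
must be carried to line $1$. The label $u_N$ thus contributes
\begin{equation}
 h(u_N)^M\,h(u_N+1)^{M-d}\prod_{d'<d}[u_N-\xi_{d'}],
\end{equation}
where $\xi_{d'}$ is the label of line $d'$. With
$\theta_N(u)=h(u)^{-M}h(u+1)^{D+1-M}$, the vector $\tilde Y$ is a trigonometric
polynomial of degree $D$ in $u_N$.

The exchange relations move any variable $u_i$ to the last position. The matrices
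$\check R$ are $\ell$-periodic and bounded as $u_i\to\pm\ii\infty$. Their poles in
$u_i$ depend on the other variables, whereas those of $\tilde Y$ do not. Hence,
$\tilde Y$ is a trigonometric polynomial of degree $D$ in each variable.

\medskip\noindent\textit{Step 4: The identification.}
By \eqref{eq:noarc}, the quotient $E=\tilde Y_{\alpha_0}/\Psi_{\alpha_0}$ is
symmetric in $u_1,\dots,u_n$ and in $u_{n+1},\dots,u_N$. It has no pole at
$u_{i+1}-u_i=-1$, and hence, by symmetry, no pole at all. In the cyclic case, it
is constant because of the degree.

In the reflecting case, we may apply the first $K$ before everything else. The
lines $1$ and $2$ then have the occupations $(1,0)$ and the labels $u_1-1$ and
$-u_1-1$. These two labels travel together, and end on adjacent empty lines. The
operator $R$ that exchanges them is a scalar at both ends. By
Lemma~\ref{lem:YBE}, the substitution $u_1\to-u_1$ therefore multiplies $\tilde Y$
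by a cosine monomial in $u_1$. Thus $E$ is divisible by $[1+u_1+u_j]$ for
$1<j\leqslant n$, and by symmetry by the first product in \eqref{eq:baser}. The
remaining quotient is independent of $u_1,\dots,u_n$, because of the degree.

Next, $\tilde Y$ vanishes if three consecutive arguments are $t+2,t+1,t$. Indeed,
by $\check R_i(1)=e_i/\tau$, each of its link patterns would contain two arcs with
a common point. For $n\geqslant2$, set $u_n=t+1$, $u_{n+1}=t$ and $u_N=-t-2$, with
$t$ and the other variables generic. We move $u_N$ to the first position, change
its sign, and move it next to $u_n$. All these operations are invertible, so
$\tilde Y$ vanishes at this point. Hence, $E$ is divisible by $[2+u_{n+1}+u_N]$,
and by symmetry by the second product in \eqref{eq:baser}. This exhausts the
degree.

A solution of the exchange relations is determined by its nested component. Thus
$\tilde Y$ is a constant multiple of $\Psi$ in the cyclic case, and of $\Phi$ in
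the reflecting case.

\medskip\noindent\textit{Step 5: The signs.}
By continuity, and by the translation invariance of $\Psi$, we may assume that the
$u_j$ increase strictly and that $|u_j|<\ell/2-1$. In the reflecting case, we also
assume $u_1>0$. All cosine monomials are then positive. The arguments of the
operators $X$ are $1+u_j-u_i$ and $1+u_i+u_j$ with $i<j$, and they lie in
$(1,\ell-1)$. Hence, all terms of $\tilde Y$ are positive. There is at least one
term, obtained by transferring as many units as possible at each step. Since
\eqref{eq:base} and \eqref{eq:baser} are positive in their respective regions, the
constant of Step 4 is positive.
\end{proof}

\section{The loop model}
\label{sec:loop}

In this section, we prove Theorem~\ref{thm:plane} and the first part of
Theorem~\ref{thm:boundary}.

\subsection{The infinite-volume limit}

Our probabilistic input is the following result \cite[Theorem 1.1]{DLM}, proved
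in the isotropic case in \cite{DST}. For $1\leqslant Q\leqslant4$, the free and
wired critical random-cluster measures on a doubly periodic isoradial graph
coincide, and have no infinite cluster. We refer to \cite{Grimmett} for the
comparison of boundary conditions.

\begin{lemma}
\label{lem:limit}
Let $1\leqslant\tau\leqslant2$. There is a measure $\PP$ with the following
property. If the rectangles $\Lambda_k$ exhaust the plane and the $\alpha_k$ are
any link patterns, then the law of $(\Pi_\Lambda,\omega_\Lambda)$ under
$\PP^{\alpha_k}_{\Lambda_k}$ converges to its law under $\PP$, for every
$\Lambda$. The same holds for wall rectangles and a measure $\PP^+$.
\end{lemma}

\begin{proof}
We colour the vertices of $\mathbb Z^2$ like a chessboard. Each tile has one black
diagonal, which we call open if it does not cross the arcs. By Euler's formula,
$\PP_\Lambda^\alpha$ is the random-cluster measure with $Q=\tau^2$ and
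$p_e/(1-p_e)=\tau([v]/[1-v])^{\pm1}$, according to the direction of the diagonal
$e$. These are the critical isoradial weights. The boundary condition is the
partition of the black boundary vertices induced by $\alpha$, and it lies between
the free and the wired one. Hence, the tiles converge in law to the unique
critical measure $\PP$. Each loop runs along a black cluster, and is therefore
finite. Thus $\Pi_\Lambda$ is determined by the tiles of a fixed box with
probability arbitrarily close to one, and the first claim follows.

In the half-plane, we choose the colours so that the wall arcs enclose black
vertices. The wall is then free, and the measure lies between those in which the
other three sides are free or wired. In the wired measure, the probability that a
given finite set is connected to these sides is at most the corresponding
probability in a wired box of the plane. It therefore tends to zero. If there is
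no such connection, we condition on the cluster of the three sides. The remaining
edges then follow a free measure on a smaller graph, which is dominated by the
free measure of the rectangle. Hence, the two extremal measures have the same
limit, whose clusters are finite. We conclude as before.
\end{proof}

\subsection{The plane}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Let $\mu_\Lambda(\alpha,\omega)$ be the numerator in \eqref{eq:main}. It is
non-negative by Proposition~\ref{prop:positive}. To \emph{absorb} a tile means to
sum over its two states and to regard it as a part of the exterior. We show that
absorbing an outer row or column of $\Lambda$ turns $\mu_\Lambda$ into a positive
multiple of the corresponding weight for the smaller rectangle.

The lower right tile has the boundary edges $a$ and $a+1$, with the parameters
$0$ and $v$. Absorbing it applies $[1-v]+[v]e_a=[1+v]\check R_a(v)$ to the vector
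$\Psi$. By \eqref{eq:exchange}, this exchanges the two parameters and multiplies
by $[1+v]$. We repeat this for the $b$ tiles of the last column. The parameter $0$
then sits on the top edge of this column, next to the first parameter $1$, and
the two corresponding points have to be joined. By Lemma~\ref{lem:reduction}, the
result is
\begin{equation}
 \label{eq:column}
 \tau^{2a-1}\bigl([1+v][2-v][2+v]\bigr)^b\,
 \Psi\bigl(0^{a-1},v^b,1^{a-1},(1+v)^b\bigr).
\end{equation}
This proves the claim for the right side, for any $\gamma$.

For the other sides, we use that $\ell-3=2$. By \eqref{eq:cyclic} and translation
invariance,
\begin{equation}
 \Psi_\alpha\bigl(0^a,v^b,1^a,(1+v)^b\bigr)
 =\Psi_{\alpha'}\bigl(v^b,1^a,(1+v)^b,2^a\bigr)
 =\Psi_{\alpha'}\bigl(0^b,\bar v^a,1^b,(1+\bar v)^a\bigr),
\end{equation}
where $\bar v=1-v$, and $\alpha'$ is $\alpha$ numbered from the lower right
corner. A quarter turn also exchanges the states A and B. Hence, it maps
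$\mu_\Lambda$ to the weight of the rotated rectangle, with $v$ replaced by
$\bar v$. The claim thus holds for all four sides. Iterating \eqref{eq:column},
first for the columns and then for the remaining slit, shows that the total mass
of $\mu_\Lambda$ is the denominator in \eqref{eq:main}.

The right-hand side of \eqref{eq:main} is therefore a probability distribution.
For every rectangle $\Lambda'\supset\Lambda$, it is the law of
$(\Pi_\Lambda,\omega_\Lambda)$ under the normalised weight $\mu_{\Lambda'}$. The
latter is a convex combination of the measures $\PP^{\alpha'}_{\Lambda'}$. We let
$\Lambda'$ exhaust the plane and obtain \eqref{eq:main} from
Lemma~\ref{lem:limit}.

The arithmetic statements follow from Lemma~\ref{lem:integral}. For $b=0$, we use
that $\tau$ is a unit of $\mathbb Z[\tau]$. For $v=\frac12$, the two tile weights
are equal, and cancel upon normalisation.
\end{proof}

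\subsection{The half-plane}
\label{sec:half}

\begin{proof}[Proof of \eqref{eq:mainr}]
The numerator is non-negative by Proposition~\ref{prop:positive}. As before, it
suffices to absorb tiles on each of the three sides. For the last column, the
computation above gives the factor
$\tau^{4a-3}([\frac32]^2[\frac52])^{2b}$.

For the two lowest rows, we absorb the first row from right to left. This moves
the first parameter $\frac12$ to the position $1$, where \eqref{eq:reflect}
replaces it by $-\frac12$. Absorbing the second row moves the next parameter
$\frac12$ to the position $2$. The wall arc joins the positions $1$ and $2$, whose
parameters are $-\frac12$ and $\frac12$. Lemma~\ref{lem:reduction} now gives the
vector of the smaller rectangle, with the factor
$\tau^{4b-3}([\frac32]^2[\frac52])^{2a}$.

For the two highest rows, we move the last parameter $\frac12$ to the position
$N$. There, \eqref{eq:reflect} replaces it by $\ell-3-\frac12=\frac32$. We move
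the preceding parameter $\frac12$ to the position $N-1$. The wall arc joins the
parameters $\frac12$ and $\frac32$, and Lemma~\ref{lem:reduction} applies again,
with a positive factor.

The first two factors give the total mass, and Lemma~\ref{lem:limit} completes
the proof.
\end{proof}

\section{The ground states}
\label{sec:chain}

In this section, we prove Theorems~\ref{thm:chain} and \ref{thm:asymptotic}, and
the second part of Theorem~\ref{thm:boundary}.

\subsection{From the ground state to the loop model}

Let $\psi\neq0$ be a vector with non-negative components on the link patterns of
$L$ points. We choose a pair $(\alpha,\alpha')$ with probability proportional to
$\psi_\alpha\psi_{\alpha'}\langle\alpha'|\alpha\rangle$, and glue the two patterns
along the $L$ points. Cutting $m$ consecutive points open defines an exterior
pattern $\Pi$ on $2m$ points. Let $\lambda(\Pi)$ be the number of loops obtained
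by closing the cut again. For a word $X$ acting on these $m$ points,
$\langle X\rangle_\psi$ is the expectation of a function of $\Pi$, namely
$\tau^{\lambda(\Pi,X)-\lambda(\Pi)}$, where $\lambda(\Pi,X)$ counts the loops when
$X$ is inserted in the cut.

Now let $\psi$ be the Perron-Frobenius vector of $-H$, for the periodic or the
open chain. In the periodic case, the link patterns are drawn in a disc. A
periodic row of tiles with $v=\frac12$ commutes with the periodic Hamiltonian, by
the Yang-Baxter equation. A double row, closed by an arc at each end, commutes
with the open Hamiltonian \cite{PRZ}. The Perron-Frobenius eigenvalue is simple,
so $\psi$ is an eigenvector of the corresponding transfer matrix.

We may therefore insert any number of rows on both sides of the gluing line,
without changing the law of $\Pi$. This gives a loop model on a strip, or on a
cylinder closed by two discs. Conditionally on everything outside a rectangle
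$\Lambda'$, its law is one of the measures $\PP^{\alpha}_{\Lambda'}$. By
Lemma~\ref{lem:limit}, the law of $\Pi$ converges to that of the exterior pattern
of a slit of length $m$. The limit is taken under $\PP$ for the periodic chain,
and for the open chain if the cut moves away from both ends. It is taken under
$\PP^+$ if the cut starts at the left end of the open chain.

\begin{proof}[Proof of Theorem~\ref{thm:asymptotic}]
The absorption of the two lowest rows in Section~\ref{sec:half} uses only the
first relation in \eqref{eq:reflect}. It thus applies for any $\gamma$ to the
arguments $(0^L,(\frac12)^{2b})$. The factors that it produces are products of
$[\frac32]$ and $[2]$, and hence positive. Therefore, $\phi_L$ is a positive
multiple of the vector on the top side of a wall rectangle with $L$ columns and
$2b$ rows, whose bottom and right sides carry the boundary weights
$\Phi_\alpha(0^L,(\frac12)^{2b})$.

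These weights are non-negative by Proposition~\ref{prop:positive}, because
$\ell\geqslant3$. For $\gamma=0$, this holds by continuity. We glue the rectangle
to its mirror image. The law of $\Pi$ for $\psi=\phi_L$ is then given by a convex
combination of measures $\PP^\alpha_{\Lambda'}$, on a wall rectangle $\Lambda'$ of
width $L$ and arbitrary height.

Consider a sequence with $L-j\to\infty$. Passing to a subsequence, we may assume
that $j\to\infty$ or that $j$ is constant. In the first case, we cut the points
$j+1,\dots,j+m$. In the second, we cut the points $1,\dots,j+m$. By
Lemma~\ref{lem:limit}, the laws of $\Pi$ for $\phi_L$ and $g_L$ have the same
limit, given by $\PP$ or $\PP^+$, respectively.
\end{proof}

\subsection{From loops to anyons}
\label{sec:anyons}

We use the standard correspondence between loops and heights \cite{PasquierADE}.
Let a system of disjoint curves cut a surface into regions. A \emph{labelling}
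assigns $x_r\in\{1,\tau\}$ to each region $r$, so that no two adjacent regions
have the label $1$. Its weight is $\prod_rx_r^{\chi(r)}$, where $\chi$ is the
Euler characteristic. The labels allowed next to $x$ have the sum $\tau x$.
Hence, summing over the label inside an innermost contractible loop removes this
loop and gives the factor $\tau$.

\begin{proof}[Proof of Theorem~\ref{thm:chain} and of \eqref{eq:chainr}]
For a link pattern $\alpha$ in a disc and a diagram $D$ on $m$ strands, we set
\begin{equation}
 \langle x|\alpha\rangle=\frac{\prod_rx_r}{\prod_{i=1}^L\sqrt{x_i}},\qquad
 \langle x'|D|x\rangle=\frac{\prod_rx_r}{x_0x_m\prod_{i=1}^{m-1}\sqrt{x_ix_i'}},
\end{equation}
if the paths are the boundary values of a labelling, and zero otherwise. Gluing
along a boundary interval lowers the Euler characteristic by one, which the two
square roots account for. Thus the second formula is the action of the
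Temperley-Lieb algebra on paths, and $\alpha\mapsto|\alpha\rangle$ commutes with
each $e_i$.

The image of the Perron-Frobenius vector is a non-zero, non-negative eigenvector
of $H$. On paths, $-H$ is non-negative and irreducible, since it connects every
path to the one in which all free labels equal $\tau$. Hence, this image is the
ground state of the golden chain.

The same gluing rule shows that the scalar product of $|\alpha\rangle$ and
$|\alpha'\rangle$ is $(1+\tau^2)\tau^k$, where $k$ is the number of loops. The
matrix element of $|x'\rangle\langle x|$ between them is
$\tau^{k-\lambda(\Pi)}x_0x_m\langle x'|D_\Pi|x\rangle$. Therefore, the
ground-state expectation of $|x'\rangle\langle x|$ equals
\begin{equation}
 \frac{x_0x_m}{1+\tau^2}\,
 \mathbb E\bigl[\tau^{-\lambda(\Pi)}\langle x'|D_\Pi|x\rangle\bigr].
\end{equation}
As $L\to\infty$, Theorem~\ref{thm:plane} gives the limiting probability
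$\Psi_\alpha(0^m,1^m)\tau^{\lambda(\alpha)-m^2}$ for $\Pi=\alpha$. This proves
Theorem~\ref{thm:chain}.

For the open chain, the outer region has the fixed label $1$, and the factor
$1+\tau^2$ is absent. By \eqref{eq:mainr}, the limiting probability is
$\Phi_\alpha(0^m,1^m)\tau^{\lambda(\alpha)+m-2m^2}$. This proves
\eqref{eq:chainr}.
\end{proof}

\section{The two-point function}
\label{sec:two}

In this section, $\ell=5$. We close a diagram $D$ around an annulus, and let
$\mathrm{tr}_wD$ be the product of $\tau$ for each contractible loop and $w$ for
each non-contractible loop. We define
\begin{equation}
 \mathcal G_m(u_1,\dots,u_m)=\sum_\alpha
 \Psi_\alpha(u_1,\dots,u_m,u_m+1,\dots,u_1+1)\,\mathrm{tr}_wD_\alpha.
\end{equation}
The non-contractible loops are those that separate the two ends of the slit.
Hence, $G_m(w)=\mathcal G_m(0^m)$ by Theorem~\ref{thm:plane}. We evaluate
$\mathcal G_m$ as a sum over subsets, of a type familiar from form factors
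\cite{Lukyanov} and from \cite{KMST}.

\begin{proposition}
\label{prop:subsets}
Let $w=\kappa+\kappa^{-1}$, $A(x)=[1+x][1-x]$ and $f(x)=-[x-2]^2/([x][x+1])$. Then
\begin{equation}
 \label{eq:subsets}
 \mathcal G_m=\prod_{i<j}A(u_i-u_j)\sum_{S\subset\{1,\dots,m\}}\kappa^{m-2|S|}
 \prod_{i\in S,\,j\notin S}f(u_i-u_j).
\end{equation}
\end{proposition}

\begin{proof}
Both sides are symmetric trigonometric polynomials of degree $2m-2$ in each
variable. For $\mathcal G_m$, the symmetry follows from \eqref{eq:exchange},
because exchanging $u_i$ and $u_{i+1}$ conjugates the argument of the trace by
$\check R_i$. On the right, a pair of indices contributes $A$ if both or neither
lie in $S$. Otherwise, it contributes
\begin{equation}
 \bar A(x)=A(x)f(x)=[x-1][x-2]^2/[x].
\end{equation}
The simple poles at $u_i=u_j$ cancel by symmetry. The proposition holds for
$m=0,1$, and we proceed by induction.

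First, let $u_{m-1}=t+1$, $u_m=t$ and $y_j=u_j-t$. The first relation in
\eqref{eq:reduction} produces an arc at the positions $m-1,m$. Through the trace,
this arc joins the positions $m+1,m+2$, whose parameters are $t+1,t+2$. We apply
the second relation in \eqref{eq:reduction}. Using $[3]=\tau$ and $[3-y]=[2+y]$,
we obtain
\begin{equation}
 \label{eq:recursion}
 \mathcal G_m=\tau^3\prod_{j=1}^{m-2}[1+y_j][2-y_j][2+y_j]^2\;\mathcal G_{m-2}.
\end{equation}
On the right-hand side of \eqref{eq:subsets}, only the terms with $m\in S$ and
$m-1\notin S$ survive, because $A(1)=\bar A(1)=0$. This pair contributes
$\bar A(-1)=\tau^3$. Together with an index $j$, it contributes
$A(y_j)\bar A(y_j-1)$ if $j\in S$, and $\bar A(-y_j)A(y_j-1)$ otherwise. Both
equal $[1+y_j][2-y_j][2+y_j]^2$. Thus the right-hand side also obeys
\eqref{eq:recursion}. By induction, symmetry and the degree, the difference of the
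two sides is a constant multiple of $\prod_{i<j}A(u_i-u_j)$.

Second, let $u_m\to\ii\infty$. If $\alpha$ does not contain the arc $(m,m+1)$,
then \eqref{eq:noarc} shows that $\Psi_\alpha$ is divisible by
$[1+u_{m+1}-u_m]$. This factor is constant for $u_{m+1}=u_m+1$, so the component
is $O([u_m]^{2m-4})$. The leading terms of the other components therefore follow
from the second relation in \eqref{eq:reduction}. The arc $(m,m+1)$ closes to a
non-contractible loop, and we find
\begin{equation}
 \mathcal G_m=w\prod_{j<m}[2+u_m-u_j][2-u_m+u_j]\;\mathcal G_{m-1}
 +O\bigl([u_m]^{2m-4}\bigr).
\end{equation}
As $x\to\ii\infty$, each of $[2+x][2-x]$, $A(x)$ and $\bar A(\pm x)$ is equivalent
to $-[x]^2$. For $\bar A$, this uses $5\gamma=\pi$. Hence, the right-hand side of
\eqref{eq:subsets} has the same leading term, and the constant is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
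Let $r=-\tau^2\sin\gamma/\gamma$ be the residue of $f$ at $0$. For distinct $u_j$
close to $0$, the residue theorem gives
\begin{equation}
 \sum_{|S|=k}\ \prod_{i\in S,\,j\notin S}f(u_i-u_j)
 =\frac1{k!}\oint\prod_{i=1}^k\frac{\diff x_i}{2\pi\ii\,r}\,
 \frac{\prod_{i,j}f(x_i-u_j)}{\prod_{i\neq j}f(x_i-x_j)},
\end{equation}
where the contours are small circles around all the $u_j$. We set $u_j=0$ and
change variables to $t=[x]/[x+1]$. We have
\begin{equation}
 \frac{[x-x']}{[x+1][x'+1]}=t-t',\qquad
 \frac{[x-x'+1]}{[x+1][x'+1]}=1-\tau t'+tt',
\end{equation}
and, at the golden point, $[x-2]=\tau([x]-[x+1])$. It follows that
\begin{equation}
 f(x-x')=-\frac{\tau^2(1-t-\tau^{-1}t'+tt')^2}{(t-t')(1-\tau t'+tt')},\qquad
 \frac{\diff x}{r}=-\frac{\diff t}{\tau^2(1-\tau t+t^2)}.
\end{equation}
In particular, $f(x)=-\tau^2(1-t)^2/t$. Since $A(0)=1$,
Proposition~\ref{prop:subsets} now gives \eqref{eq:I}.

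The event $K_m=m$ is the event $\Pi=\alpha_0$. By \eqref{eq:base}, we have
$\Psi_{\alpha_0}(0^m,1^m)=1$, so its probability is $\tau^{m-m^2}$.

Finally, the function $x_i\sigma_i$ takes the values $\tau$ and $-1$. It is an
eigenvector of the adjacency matrix of the labels, with the eigenvalue
$-\tau^{-1}$ and the square norm $1+\tau^2$. The labelling rule of
Section~\ref{sec:anyons}, applied to the annulus, therefore gives
\begin{equation}
 \sum_xx_0\sigma_0\,x_m\sigma_m\langle x|D|x\rangle
 =(1+\tau^2)\,\mathrm{tr}_{-1/\tau}D.
\end{equation}
Together with Theorem~\ref{thm:chain}, this proves the first formula in
\eqref{eq:gauss}.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

We have shown that the polynomial solutions of the qKZ equations solve a second
statistical model. For $\tau=1$, they are the ground states on a cylinder and on a
strip. For the golden ratio, they are the density matrices in the plane and in the
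half-plane. This determines all local correlations of the golden chain and of the
associated random-cluster model, and gives the two-point function at every
distance. For all $1\leqslant\tau\leqslant2$, the homogeneous reflecting solution
reproduces the local correlations of the ground state as the length grows.

Several questions remain open. First, we have not extracted the large-distance
asymptotics of \eqref{eq:I}, which should give the amplitudes of the tricritical
Ising correlations on the lattice. Second, our proofs suggest that $\Psi$
describes the loop model on a cone of angle $(\ell-3)\pi$ for every $\ell>3$, and
$\Phi$ on a wedge of half this angle. It would be interesting to understand the
boundary parameter $\beta$ of \cite{HL} in this setting. Third, an elliptic
version of Theorem~\ref{thm:plane} should express the multi-point probabilities of
the hard-square model on its first-order line through theta functions. Finally,
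for the higher-spin solutions of level $k$ \cite{FZJspin}, the shift $\ell-3$ is
replaced by $\ell-k-2$. We therefore expect a similar solution for $\ell=k+4$,
which corresponds to the series of $\mathcal N=1$ superconformal minimal models.

\end{document}
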